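# Entropy controls the geometry of CAT(0) lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Bishop–Gromov inequality for cocompact CAT(0) spaces in which the entropy replaces the lower curvature bound and the constants depend only on the dimension. It follows that, in each dimension, closed nonpositively curved manifolds with bounded entropy and diameter have finitely many homeomorphism types. This answers a question of Cerocchi and Sambusetti in every fixed dimension. We also prove a finiteness theorem for CAT(0) groups, a Margulis lemma, a volume bound and a gap theorem for flat manifolds. None of these results assumes a lower curvature bound, a packing bound or hyperbolicity.

## 1. Introduction

All CAT(0) spaces are proper, balls are closed, dim is the covering dimension, and $n\ge1$. An isometric action of $\Gamma$ on $X$ is *geometric* if it is cocompact and the sets
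$$\Gamma_x(R)=\{\gamma\in\Gamma: d(x,\gamma x)\le R\}$$
are finite. Its *codiameter* is $\operatorname{diam}(\Gamma\backslash X)$.

The *entropy* $\operatorname{Ent}(X)$ is the exponential growth rate of the number of unit balls needed to cover $B(x,R)$. For a geometric action it equals the growth rate of $\mu(B(x,R))$ for every nonzero invariant Radon measure $\mu$. For a closed manifold $M$ of curvature $K\le0$ we put $\operatorname{Ent}(M)=\operatorname{Ent}(\widetilde M)$. This is the topological entropy of the geodesic flow [Ma]. Finally, $\operatorname{Pack}(R,r)$ is the largest number of points at mutual distances $>2r$ in a ball of radius $R$.

### Previous results

Buyalo [Bu] proved that closed $n$-manifolds with $-1\le K\le 0$ and bounded diameter have finitely many homeomorphism types.

Cavallucci and Sambusetti replaced the lower curvature bound by a packing bound $\operatorname{Pack}(3r_0,r_0)\le P_0$. For geodesically complete CAT(0) spaces with bounded packing and codiameter, they proved finiteness theorems [CS1], and compactness theorems and an entropy gap [CS2]. All their constants depend on $P_0$ and $r_0$.

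A packing bound implies an entropy bound. The programme of Besson, Courtois, Gallot and Sambusetti is to obtain such theorems from the entropy bound itself. The best results in this direction need an additional uniform hyperbolicity hypothesis.

* For $\delta$-hyperbolic spaces, Besson, Courtois, Gallot and Sambusetti proved a Bishop–Gromov inequality at scales $r\ge10(D+\delta)$, where $D$ is the codiameter [BCGS1, Theorem 5.1]. They deduced finiteness of torsion-free groups when $\delta$, $D$ and the entropy are bounded [BCGS2].
* Cerocchi and Sambusetti [CeS] proved finiteness for groups with a $k$-acylindrical splitting, with $k$ fixed, and for nonpositively curved manifolds with a negatively curved splitting. They call it "a challenging open question" whether finiteness holds for all closed negatively curved manifolds with bounded entropy and diameter.

### New results

Put $C_n=(3n+3)^{4(n+1)^2}$.

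**Theorem A (Bishop–Gromov inequality).** *Let $X$ be a CAT(0) space of dimension at most $n$, with a nonzero Radon measure $\mu$. Suppose that a group of $\mu$-preserving isometries acts so that every orbit meets every ball of radius $D\ge0$. Let $h=\limsup_{R\to\infty}R^{-1}\log\mu(B(x,R))$. Then*
$$\mu(B(x,R))\le \exp\!\big(C_n(h+1/r)R\big)\,\mu(B(x,r))$$
*for all $x\in X$ and all $R\ge r>0$ with $r\ge C_nD$.*

Iterating the case $R=2r$ gives the more familiar form
$$\frac{\mu(B(x,R))}{\mu(B(x,r))}\le (2R/r)^{3C_n}e^{4C_nhR}.$$

**Theorem B (packing and volume).** *Let $X$ be a geodesically complete CAT(0) space of dimension at most $n$ and entropy $h$, with a geometric action of codiameter at most $D$. Then for every $r>0$,*
$$\operatorname{Pack}(3r,r)\le\exp\!\big(9C_n^2(1+h\max\{r,D\})\big).$$
*If $X$ is a Riemannian $n$-manifold, then, with $C_n'$ depending only on $n$,*
$$\operatorname{Vol}B(x,r)\le r^n\exp\!\big(C_n'(1+h\max\{r,D\})\big).$$

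Conversely, if $P=\operatorname{Pack}(3r,r)$, then $hr\le\log(1+P)$ and $\dim X\le P/2$; see [CS2, §2.3]. Thus $1+hD$ and $\log(1+\operatorname{Pack}(3D,D))$ agree up to a factor depending only on the dimension.

By [CS2, §4.2], a family of lattices in geodesically complete CAT(0) spaces with bounded codiameter is precompact in the equivariant Gromov–Hausdorff topology exactly when it is uniformly packed. Hence **such a family is precompact if and only if its dimensions and entropies are bounded**. In particular, bounds on dimension, entropy and codiameter imply the standing packing hypothesis of [CS1, CS2].

**Theorem C (Margulis lemma and entropy gap).** *There are positive constants $\varepsilon(n,H)$ and $\varepsilon_n$ with the following properties. Let $\Gamma$ act geometrically, with codiameter at most $D>0$, on a CAT(0) space $X$ of dimension at most $n$.*

1. *If $\operatorname{Ent}(X)\,D\le H$, then $\Gamma_x(\varepsilon(n,H)D)$ generates a virtually abelian group for every $x\in X$.*
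2. *If $\operatorname{Ent}(X)\,D\le\varepsilon_n$, then $\Gamma$ is virtually abelian. If $X$ is also geodesically complete, it is a Euclidean space.*

So every non-flat closed $n$-manifold with $K\le0$ satisfies $\operatorname{Ent}(M)\operatorname{diam}(M)>\varepsilon_n$.

**Theorem D (finiteness of groups).** *Fix $n,q,H$. Up to isomorphism, there are only finitely many groups $\Gamma$ whose finite subgroups have order at most $q$ and which act geometrically on some CAT(0) space $X$ with*
$$\dim X\le n,\qquad \operatorname{Ent}(X)\operatorname{diam}(\Gamma\backslash X)\le H.$$

Unlike the finiteness theorem of [CS1], Theorem D does not require geodesic completeness.

**Theorem E (finiteness of manifolds).** *Fix $n$ and $H$. The closed Riemannian $n$-manifolds with $K\le0$ and $\operatorname{Ent}(M)\operatorname{diam}(M)\le H$ have finitely many homeomorphism types, and finitely many diffeomorphism types if $n\ne4$. Those whose universal cover has no Euclidean factor satisfy*
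$$\operatorname{inj}(M)\ge c(n,H)\operatorname{diam}(M),\qquad c(n,H)>0.$$

### Idea of the proof

The main new argument is the proof of Theorem A. If the inequality fails, the probability measures proportional to $e^{-s\,d(y,\cdot)}\mu$ put much of their mass far from $y$, even for very large $s$. We take a random walk of $n+1$ unit steps. The $j$-th step heads toward a point drawn from such a measure with exponent $s_j$, where
$$s_1\gg s_2\gg\dots\gg s_{n+1}>h.$$
With positive probability, each step is almost orthogonal to the simplex spanned by all earlier positions. This forces $\dim X\ge n+1$.

## 2. A criterion for large dimension

Let $y_0,\dots,y_m$ be points of a CAT(0) space $X$, and write $[j]=\{0,\dots,j\}$. For nonempty $I\subset[m]$, define a compact set $S(I)$ by iterated coning:
$$S(\{i\})=\{y_i\},\qquad S(I)=\bigcup_{q\in S(I\setminus\{j\})}[q,y_j]\quad\text{if } |I|\ge2,\ j=\max I.$$
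It lies in the convex hull of $\{y_i:i\in I\}$. Coning along linearly parametrized geodesics gives a continuous map $\sigma:\Delta^m\to X$ that maps the face with vertex set $I$ onto $S(I)$.

**Lemma 2.1.** *Let $0<\varepsilon\le\frac12(2m+1)^{1-m}$. Suppose that for each $j=1,\dots,m$ we have $d(y_{j-1},y_j)=1$, and that there is a convex 1-Lipschitz function $f_j:X\to\mathbb R$ with*
$$f_j(y_j)=-1,\qquad |f_j|\le\varepsilon\ \text{ on } S([j-1]).$$
*Then $\dim X\ge m$.*

*Proof.* Suppose $\dim X\le m-1$. We first show that the $m+1$ sets $S([m]\setminus\{k\})$ have a common point.

Otherwise their complements $U_k$ form an open cover of $X$. By the dimension bound, there is an open cover by sets $V_k\subset U_k$ with $\bigcap_kV_k=\emptyset$. The open sets $\sigma^{-1}(V_k)$ cover $\Delta^m$, and the $k$-th one misses the facet opposite the $k$-th vertex. By Sperner's lemma they have a common point, which is a contradiction.

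So let $p$ lie in all the sets $S([m]\setminus\{k\})$. Put $\rho_j=((2m+1)^{m-j}-1)\varepsilon$. We prove by downward induction on $j=m,\dots,1$ that
$$d\big(p,S([j]\setminus\{k\})\big)\le\rho_j\quad\text{for all }k\in[j].\tag{1}$$
This holds for $j=m$. Assume it for some $j\ge2$. The case $k=j$ gives $f_j(p)\ge-\varepsilon-\rho_j$.

For $k<j$, choose $p'\in S([j]\setminus\{k\})$ with $d(p,p')\le\rho_j$. The point $p'$ lies a fraction $t$ of the way from some $q\in S([j-1]\setminus\{k\})$ to $y_j$. By convexity,
$$-\varepsilon-2\rho_j\le f_j(p')\le(1-t)f_j(q)-t\le\varepsilon-t.$$
Hence $t\le2(\varepsilon+\rho_j)$. Since $d(q,y_j)\le m$, we get
$$d(p,q)\le\rho_j+2m(\varepsilon+\rho_j)=\rho_{j-1}.$$
This proves (1).

For $j=1$, (1) says that $p$ is within $\rho_1<\frac12$ of both $y_0$ and $y_1$. This contradicts $d(y_0,y_1)=1$. ∎

**Lemma 2.2.** *Suppose $d(y_{i-1},y_i)\le1$ for $1\le i\le j$, where $j\le m$. For every positive integer $N$, the set $S([j])$ has a $1/N$-dense subset with at most $(m^2N)^m$ points.*

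*Proof.* Given $(t_1,\dots,t_j)\in[0,1]^j$, let $q_0=y_0$, and let $q_i$ lie a fraction $t_i$ of the way from $q_{i-1}$ to $y_i$. The map $(t_1,\dots,t_j)\mapsto q_j$ has image $S([j])$. It is $m$-Lipschitz in each variable, because $d(q_{i-1},y_i)\le m$ and the metric is convex. Take the image of the grid whose coordinates are the positive multiples of $1/(m^2N)$. ∎

## 3. Proof of Theorem A

We may assume $h<\infty$. The group action is used only through the inequality
$$\mu(B(x,t))\le\mu(B(y,t+D))\qquad(x,y\in X,\ t\ge0).\tag{2}$$

### 3.1. Exponentially weighted measures

For $s>h$ define, as in Patterson's construction [Pa],
$$Z_s(y)=\int_Xe^{-s\,d(y,z)}\,d\mu(z)\in(0,\infty),\qquad d\nu_s^y(z)=\frac{e^{-s\,d(y,z)}}{Z_s(y)}\,d\mu(z).$$
Since $Z_s(x)=s\int_0^\infty e^{-st}\mu(B(x,t))\,dt$, inequality (2) gives
$$Z_s(x)\le e^{sD}Z_s(y)\qquad\text{for all }x,y\in X.\tag{3}$$

Let $T(y,z)$ be the point of $[y,z]$ at distance $\min\{1,d(y,z)\}$ from $y$. The map $T$ is continuous.

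**Lemma 3.1.** *Let $s>h$, let $x,y,p,w\in X$, and let $t,\eta>0$. Then:*

(a) $\nu_s^y\le e^{2s\,d(x,y)}\,\nu_s^x$;

(b) $\nu_s^y\{z: d(p,z)\le d(y,z)-t\}\le e^{-s(t-D)}$;

(c) $\nu_s^y\{z: d(w,T(y,z))\le d(w,y)-\eta\}\le e^{-s(\eta^2/2-D)}$.

*Proof.* (a) Replacing $y$ by $x$ changes the numerator and the denominator of the density each by a factor of at most $e^{s\,d(x,y)}$.

(b) If $E$ is the set in question, then $Z_s(p)\ge e^{st}Z_s(y)\,\nu_s^y(E)$. Now apply (3).

(c) We may assume $d(w,y)\ge\eta$. Let $p$ be the projection of $y$ to the convex set $K=B(w,d(w,y)-\eta)$, so that $d(y,p)=\eta$.

Suppose $y'=T(y,z)$ lies in $K$, and put $\ell=d(y,y')\le1$. Projection to a convex set in a CAT(0) space satisfies $\ell^2\ge d(y,p)^2+d(p,y')^2$; see [BH, II.2.4]. Therefore
$$d(p,y')\le\sqrt{\ell^2-\eta^2}\le\ell-\eta^2/2.$$
Since $y'\in[y,z]$, it follows that $d(p,z)\le d(y,z)-\eta^2/2$. The point $p$ does not depend on $z$, so (b) applies. ∎

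### 3.2. The random walk

Set
$$m=n+1,\qquad N=(3m)^m,\qquad\eta=1/N,\qquad s_j=N^{3(m+1-j)}(h+1)\quad(1\le j\le m).$$
Then $C_n=N^{4m}$, $N\ge9m^2\ge18m$ and $N\ge2^m$. Moreover $s_j>h$, $s_j\ge N^3$, and $s_i\ge N^3s_j$ for $i<j$.

**Proposition 3.2.** *If $D\le\eta^2/4$, then $\nu_{s_j}^y(B(y,1))>\frac12$ for some $y\in X$ and some $j$.*

*Proof.* Suppose not. Fix $y_0\in X$ and define random points successively for $j=1,\dots,m$. Given $z_1,\dots,z_{j-1}$, choose $z_j$ with law $\nu_{s_j}^{y_{j-1}}$, and put
$$y_j=T(y_{j-1},z_j),\qquad f_j=d(z_j,\cdot)-d(z_j,y_{j-1}).$$
Each $f_j$ is convex and 1-Lipschitz, and $f_j(y_{j-1})=0$.

Let $F$ be the event that $d(y_{j-1},z_j)>1$ for all $j$. By assumption,
$$\mathbb P(F)\ge2^{-m}.\tag{4}$$
On $F$ we have $d(y_{j-1},y_j)=1$ and $f_j(y_j)=-1$ for all $j$.

We now bound the probabilities of two kinds of bad events. Both are closed conditions on $(z_1,\dots,z_m)$, hence measurable.

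**First kind.** Let $U_j$ be the event that $f_j\le-2\eta$ somewhere on $S([j-1])$. Condition on $z_1,\dots,z_{j-1}$ and take the $\eta$-dense subset of $S([j-1])$ given by Lemma 2.2. On $U_j$ we have $f_j\le-\eta$ at one of its points. By Lemma 3.1(b),
$$\mathbb P(U_j)\le(m^2N)^m e^{-s_j(\eta-D)}\le N^{2m}e^{-N^2/2}\le e^{-N}.\tag{5}$$
The last inequality uses $N^{2m}\le e^{2mN}\le e^{N^2/9}$.

**Second kind.** For $1\le i<j\le m$, let $V_{ij}$ be the event that $f_j(y_i)\le f_j(y_{i-1})-\eta$. Equivalently, $z_j$ belongs to the set
$$W_i=\{w: d(w,y_i)\le d(w,y_{i-1})-\eta\},$$
which is determined by $z_1,\dots,z_i$. Since $d(y_0,y_{j-1})\le m$, Lemma 3.1(a) and Fubini's theorem give
$$\mathbb P(V_{ij})=\mathbb E\big[\nu_{s_j}^{y_{j-1}}(W_i)\big]\le e^{2ms_j}\int_X\mathbb P(w\in W_i)\,d\nu_{s_j}^{y_0}(w).$$
For fixed $w$, condition on $z_1,\dots,z_{i-1}$ and apply Lemma 3.1(c) to the $i$-th step. This gives
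$$\mathbb P(w\in W_i)\le e^{-s_i\eta^2/4}\le e^{-Ns_j/4}.$$
Hence
$$\mathbb P(V_{ij})\le e^{(2m-N/4)s_j}\le e^{-s_j}\le e^{-N}.\tag{6}$$

There are at most $m^2\le N$ bad events. By (5) and (6), their union has probability at most $Ne^{-N}<1/N\le2^{-m}$. By (4), some outcome in $F$ avoids all of them. Fix such an outcome.

Since $U_j$ fails, $f_j>-2\eta$ on $S([j-1])$. Since every $V_{ij}$ fails, $f_j(y_{i-1})<f_j(y_i)+\eta$ for $1\le i<j$. Together with $f_j(y_{j-1})=0$, this gives $f_j(y_i)\le m\eta$ for $0\le i<j$. By convexity, $f_j\le m\eta$ on $S([j-1])$.

The hypotheses of Lemma 2.1 therefore hold with
$$\varepsilon=m\eta=\tfrac13(3m)^{1-m}\le\tfrac12(2m+1)^{1-m}.$$
So $\dim X\ge m=n+1$, a contradiction. ∎

### 3.3. Conclusion

Theorem A is scale invariant, so we may assume $r=2$. Then $D\le2/C_n\le\eta^2/4$. Proposition 3.2 provides a point $y$ and an exponent $s$ with $1\le s\le N^{3m}(h+1)$ and $Z_s(y)\le2\mu(B(y,1))$. For $R\ge2$, inequalities (3) and (2) give
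$$\mu(B(x,R))\le e^{sR}Z_s(x)\le2e^{s(R+D)}\mu(B(y,1))\le e^{3sR}\mu(B(x,2)).$$
Finally, $3s\le6N^{3m}(h+\frac12)\le C_n(h+\frac12)$. This proves Theorem A. ∎

## 4. Proof of Theorem B

**Packing.** We prove more generally that, for $0<r\le R$,
$$\operatorname{Pack}(R,r)\le\exp\!\big(3C_n^2(1+h\max\{r,D\})\,R/r\big).\tag{7}$$

Let the points $x_i\in B(x,R)$ have mutual distances $>2r$. Put $\rho=\max\{r,C_nD\}$ and $\lambda=\rho/r\ge1$. Extend each $[x,x_i]$ to a segment $[x,x_i']$ that is $\lambda$ times as long. By convexity of the metric, $d(x_i',x_k')\ge\lambda\, d(x_i,x_k)>2\rho$ for $i\neq k$.

The balls $B(x_k',\rho)$ are therefore disjoint. For any $i$, they all lie in $B(x_i',3\lambda R)$. Take an invariant Radon measure $\mu\neq0$ and choose $i$ to minimize $\mu(B(x_i',\rho))$. By Theorem A, the number of balls is at most $\exp(3C_n(h\rho+1)R/r)$. This implies (7).

**Volume.** We use distance coordinates, in the spirit of the strainer maps of Lytchak and Nagano [LN1]. Write $d_a=d(a,\cdot)$ and put $\delta=1/(8\sqrt n)$. Let $\mathcal N$ be a maximal subset of $B(x,2r)$ with mutual distances $>\delta r$. By (7),
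$$\log|\mathcal N|\le96\sqrt n\,C_n^2\,(1+h\max\{r,D\}).$$

To each tuple $(a_1,b_1,\dots,a_n,b_n)\in\mathcal N^{2n}$ associate a closed set $E\subset B(x,r)$. It consists of the points $p$ at distance at least $r/2$ from all $a_i,b_i$ for which some orthonormal basis $e_1,\dots,e_n$ of $T_pX$ satisfies
$$|\nabla d_{a_i}(p)+e_i|\le2\delta,\qquad|\nabla d_{b_i}(p)-e_i|\le2\delta\qquad(1\le i\le n).$$
These sets cover $B(x,r)$. Indeed, given $p$ and an orthonormal basis, choose $a_i$ and $b_i$ within $\delta r$ of $\exp_p(re_i)$ and $\exp_p(-re_i)$. By angle comparison, the errors in direction are at most $\arcsin\delta\le2\delta$.

Let $p\neq q$ lie in one such set $E$, and let $c$ be the unit speed geodesic from $p$ to $q$. For the basis at $p$, some $i$ satisfies $|\langle c'(0),e_i\rangle|\ge 1/\sqrt n=8\delta$. There are two cases.

* If $\langle c'(0),e_i\rangle\le-8\delta$, the convex function $d_{a_i}\circ c$ has derivative at least $6\delta$ at $p$. So $d_{a_i}(q)-d_{a_i}(p)\ge6\delta\, d(p,q)$.
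* If $\langle c'(0),e_i\rangle\ge8\delta$, the convex function $d_{b_i}\circ c$ has derivative at least $6\delta$ at $p$, hence also at $q$. At $q$ we have $|\nabla d_{a_i}+\nabla d_{b_i}|\le4\delta$, so $d_{a_i}\circ c$ has derivative at most $-2\delta$ there. By convexity, $d_{a_i}(p)-d_{a_i}(q)\ge2\delta\, d(p,q)$.

Thus $(d_{a_1},\dots,d_{a_n})$ maps $E$ injectively into a cube of side $2r$, with a $(2\delta)^{-1}$-Lipschitz inverse. Hence $\operatorname{Vol}E\le(r/\delta)^n$, and
$$\operatorname{Vol}B(x,r)\le|\mathcal N|^{2n}(r/\delta)^n.$$
This proves Theorem B. ∎

## 5. Proof of Theorem C

We use the following theorem of Breuillard, Green and Tao [BGT, Corollary 1.7].

> For every $K\ge1$ there is an integer $\kappa(K)$ such that every finite nonempty subset $A$ of a group with $|A\cdot A|\le K|A|$ is covered by $\kappa(K)$ left cosets of a finite-by-nilpotent subgroup.

A finite-by-nilpotent group is virtually nilpotent, because the centralizer of the finite normal subgroup is nilpotent. A virtually nilpotent subgroup of a CAT(0) group is finitely generated and virtually abelian [BH, II.7.8].

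Suppose $\operatorname{Ent}(X)D\le H$ and put $r=C_nD$. Theorem A, applied to $\mu=\sum_{\gamma\in\Gamma}\delta_{\gamma x}$, gives
$$|\Gamma_x(r)\cdot\Gamma_x(r)|\le|\Gamma_x(2r)|\le e^{2C_n(C_nH+1)}|\Gamma_x(r)|.$$
We obtain the following.

**Lemma 5.1.** *The set $\Gamma_x(C_nD)$ is covered by $\kappa=\kappa(n,H)$ left cosets of a finitely generated virtually abelian subgroup $G$.*

Part (1) now follows as in [BGT, §11]. Put $\varepsilon(n,H)=1/\kappa$ and $S=\Gamma_x(D/\kappa)$. This set is symmetric and contains the identity. The subsets $S^kG/G$ of $\Gamma/G$ increase with $k\ge0$, and they have at most $\kappa$ elements for $k\le\kappa$. So two consecutive ones coincide, and the sequence is constant from then on. Hence $\langle S\rangle\cap G$ has finite index in $\langle S\rangle$, which proves (1).

For (2), put $\varepsilon_n=\varepsilon(n,1)/3$ and $D'=D/\varepsilon_n\ge D$. Then $\operatorname{Ent}(X)D'\le1$. By (1), applied with $D'$ in place of $D$, the set $\Gamma_x(3D)$ generates a virtually abelian group. But this set generates $\Gamma$.

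By [BH, II.7.2], $\Gamma$ then preserves a flat. The last assertion of Theorem C follows from a standard fact.

**Lemma 5.2.** *If a group acts cocompactly on a geodesically complete CAT(0) space $X$, then every nonempty invariant closed convex subset equals $X$.*

*Proof.* The distance to the subset is convex and bounded, so it is constant on every geodesic line. Every point lies on a line that meets the subset. ∎

## 6. Proofs of Theorems D and E

Theorem A bounds the ratios $|\Gamma_x(R)|/|\Gamma_x(r)|$ but not the cardinalities themselves, since the action may be collapsed. We undo the collapse by stretching Euclidean factors. This idea is due to Buyalo [Bu] and to Cavallucci and Sambusetti [CS1]. The version below does not need geodesic completeness.

Let $\Gamma$ act geometrically on $X$. Suppose that $X$ contains an invariant closed convex subset $Y\times\mathbb R^k$, with $k\ge1$, on which $\Gamma$ acts by product isometries. A *stretch* replaces $X$ by this subset and multiplies the metric of $\mathbb R^k$ by some $t\ge1$.

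The new action is geometric. The new space is isometric to the original subset $Y\times\mathbb R^k$, so the entropy is unchanged and the dimension does not increase.

Fix $n$ and $q$. A *bounded sequence* is a sequence of geometric actions of groups $\Gamma_j$ on pointed CAT(0) spaces $(X_j,o_j)$ such that $\dim X_j\le n$, the finite subgroups of $\Gamma_j$ have order at most $q$, and the codiameters and entropies are uniformly bounded. Write $B_j(R)=(\Gamma_j)_{o_j}(R)$.

**Proposition 6.1.** *By passing to subsequences, changing base points and applying finitely many stretches, every bounded sequence can be turned into a bounded sequence with $\sup_j|B_j(R)|<\infty$ for every $R$.*

*Proof.* For any bounded sequence, let $D>0$ bound the codiameters and put $r=C_nD$. Then $B_j(r)$ generates $\Gamma_j$. By Theorem A,
$$\sup_j|B_j(R)|/|B_j(r)|<\infty\quad\text{for every }R.\tag{8}$$

Call a sequence of subgroups $A_j\le\Gamma_j$ *large* if, for every $R$, the number of left cosets of $A_j$ meeting $B_j(R)$ is bounded in $j$. The following are equivalent:

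(i) $(A_j)$ is large;

(ii) $B_j(r)$ meets boundedly many left cosets of $A_j$;

(iii) $\inf_j|A_j\cap B_j(2r)|/|B_j(r)|>0$.

Clearly (i) implies (ii). If (ii) holds, some coset contains a definite fraction of $B_j(r)$. Multiplying this fraction on the left by the inverse of one of its elements gives (iii). Finally, each coset meeting $B_j(R)$ contains at least $|A_j\cap B_j(2r)|$ elements of $B_j(R+2r)$. So (iii) and (8) imply (i).

Directly from the definition, largeness is preserved by intersecting two large sequences, by passing to subgroups of bounded index, and by conjugating by elements of $B_j(r)$.

**Step 1: there is a large sequence of free abelian subgroups of rank at most $n$.**

By Lemma 5.1 and (ii), there is a large sequence of finitely generated virtually abelian subgroups $G_j$. By [BH, II.7.2], $G_j$ acts properly and cocompactly on a flat of some dimension $k\le n$. The kernel $L$ of this action has order at most $q$.

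Let $T$ consist of the elements of $G_j$ that centralize $L$ and act on the flat by translations. By Bieberbach's theorem, the index of $T$ is bounded in terms of $n$ and $q$. Choose $a_1,\dots,a_k\in T$ that map to a basis of the translation lattice of $T$. Their commutators lie in $L$ and commute with all the $a_i$, so
$$[a_i^{q!},a_l]=[a_i,a_l]^{q!}=1.$$
Hence the elements $a_i^{q!}$ generate a copy of $\mathbb Z^k$ of index at most $q\,(q!)^k$ in $T$. This proves Step 1.

**Step 2: lowering the rank.**

Pass to a subsequence so that $A_j\cong\mathbb Z^k$ is large, with $k$ constant. If $k=0$, the proposition is proved. So it suffices, when $k\ge1$, to produce a large sequence of free abelian groups of smaller rank using the allowed operations.

Suppose that for infinitely many $j$ some $\gamma_j\in B_j(r)$ makes $A_j\cap\gamma_jA_j\gamma_j^{-1}$ have rank less than $k$. Then these intersections are the required sequence. Otherwise, after discarding finitely many $j$, every element of $B_j(r)$ commensurates $A_j$. Hence all of $\Gamma_j$ does.

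By the Flat Torus Theorem [BH, II.7.1], $A_j$ acts as a lattice of translations on a $k$-flat $F_j$, and each element of $A_j$ attains its minimal displacement on $F_j$. Move the base point to $F_j$, and write $B_j'$ for the resulting sets. Then
$$A_j\cap B_j(2r)\subset A_j\cap B_j'(2r),\qquad |B_j'(r)|\le|B_j(r+2D)|.$$
By (8) and (iii), $(A_j)$ remains large. So we may assume $o_j\in F_j$.

For $\gamma\in\Gamma_j$, the group $A_j\cap\gamma A_j\gamma^{-1}$ acts cocompactly on both $F_j$ and $\gamma F_j$. These flats are therefore at finite Hausdorff distance, that is, parallel. The union of all flats parallel to $F_j$ is a closed convex product $Y_j\times\mathbb R^k$ whose fibres $\{y\}\times\mathbb R^k$ are these flats [KL, §2.3]. The group $\Gamma_j$ permutes the fibres, so it acts by product isometries [BH, I.5.3]. Write $o_j=(y_j,0)$. Then $A_j$ fixes $y_j$.

Let $\lambda_j$ be the least number such that the translations in $A_j$ of length at most $\lambda_j$ span $\mathbb R^k$. Apply the stretch with $t_j=\max\{1,1/\lambda_j\}$. We check that the codiameters stay bounded. This is clear when $t_j=1$.

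When $t_j>1$, the stretched lattice contains $k$ independent vectors of length at most 1, so it is $k$-dense in $\mathbb R^k$. Any point can be moved by $\Gamma_j$ to a point $(y,v)$ with $d(y,y_j)\le D$. An element of $A_j$ then moves it into the new ball $B(o_j,D+k)$. So the new codiameter is at most $2(D+n)$.

The new sequence is therefore bounded. The sets $B_j(R)$ have only shrunk, so $(A_j)$ is still large. In the new metric, $\lambda_j\ge1$.

Let $A_j'\le A_j$ be generated by the translations of length less than 1. It has rank less than $k$. Translation vectors in different cosets of $A_j'$ are at distance at least 1 from each other. So $A_j\cap B_j(2R)$ meets at most $(4R+1)^k$ cosets of $A_j'$. For $\gamma\in B_j(R)$ we have
$$\gamma A_j\cap B_j(R)\subset\gamma\,(A_j\cap B_j(2R)).$$
It follows that $(A_j')$ is large. This completes Step 2. ∎

**Proof of Theorem D.** Suppose there are infinitely many pairwise non-isomorphic such groups $\Gamma_j$. After rescaling, their actions form a bounded sequence. By Proposition 6.1 we may assume that the codiameters are at most some $D>0$ and that $|B_j(4D)|$ is bounded.

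The translates of the open ball of radius $2D$ about $o_j$ cover the simply connected space $X_j$. By Macbeath's theorem [BH, I.8.10], $\Gamma_j$ has a presentation with generators in $B_j(4D)$ and relators of length at most 3. There are only finitely many presentations of this kind with a bounded number of generators. This is a contradiction. ∎

**Proof of Theorem E.** Let $M_j$ be any sequence in the class, rescaled to diameter 1. The actions of $\pi_1(M_j)$ on $\widetilde M_j$ form a bounded sequence with $q=1$.

By Lemma 5.2, the invariant subset used in a stretch is all of $\widetilde M_j$. A stretch therefore rescales a Euclidean factor of the universal cover, and gives another Riemannian metric with $K\le0$ on the same manifold $M_j$. If $\widetilde M_j$ has no Euclidean factor, no stretch occurs.

By Proposition 6.1, after passing to a subsequence and changing the metrics in this way, we may assume that $\operatorname{diam}M_j\le D$, that the entropies are bounded, and that $|B_j(2D+1)|\le b$ for some $b$.

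A closed geodesic of length $\ell$ in $M_j$ gives an element $\gamma$ that translates by $\ell$ along an axis meeting $B(o_j,D)$. The powers $\gamma^i$ with $0\le i\le1/\ell$ are distinct and lie in $B_j(2D+1)$. Hence $\ell\ge1/b$, and
$$\operatorname{inj}(M_j)\ge1/(2b).$$
When there is no Euclidean factor, the metrics were not changed. So no sequence of such manifolds has $\operatorname{inj}/\operatorname{diam}\to0$. This proves the last assertion of the theorem.

In general, (7) and Gromov's precompactness criterion show that a subsequence of the $M_j$ converges to a compact metric space. We apply a theorem of Lytchak and Nagano [LN2, Theorem 1.3]: if closed Riemannian $n$-manifolds with a uniform upper curvature bound and a uniform positive lower bound on the injectivity radius converge to a compact space, then all but finitely many are homeomorphic to the limit.

Thus every sequence in the class has a subsequence of mutually homeomorphic manifolds, and there are finitely many homeomorphism types. Finally, a closed topological manifold has a unique smooth structure up to diffeomorphism if $n\le3$, and at most finitely many if $n\ge5$ [KS]. ∎

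## 7. The hypotheses

* **Scale.** Theorem A fails at scales much smaller than $D$. Take a regular tree of large valence $v$, with unit edges and length measure. Then $h=\log(v-1)$. For $r=1/h$ and $x$ at distance $r$ from a vertex, $\mu(B(x,2r))/\mu(B(x,r))\ge v/2$, although $hr=1$.
* **Nonpositive curvature.** Three-dimensional nilmanifolds have zero entropy and infinitely many fundamental groups. So Theorem E fails for general aspherical manifolds.
* **Torsion.** Some restriction on torsion is needed in Theorem D, even for faithful actions on one fixed regular tree [BK].
* **Dimension.** The examples $\mathbb Z^n\curvearrowright\mathbb R^n$ show that the dimension bound is needed in Theorems A, B, D and E.

The question in [CeS] can also be read as asking for finiteness of negatively curved manifolds over all dimensions at once. We do not prove that version. By Theorem E, it reduces to deciding whether a bound on $\operatorname{Ent}\cdot\operatorname{diam}$ bounds the dimension of a closed negatively curved manifold. The constants in Theorems A and B are explicit, while those in Theorems C, D and E are not.
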